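# Sharp Heawood bounds in every dimension, and tight triangulations that are not minimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and all large $b$, we determine the least number of vertices in a triangulation of the connected sum of $b$ copies of $S^{d-1}\times S^1$, or of the twisted bundle. This extends the theorems of Ringel and Jungerman–Ringel to all dimensions and answers a question of Lutz, Sulanke and Swartz. We obtain infinitely many tight triangulations in each dimension $d\geq 3$, and we disprove the Kühnel–Lutz conjecture that tight triangulations are minimal. We also prove the vertex-link case of a conjecture of Abu-Fraiha and Meshulam in every dimension.

## 1. Introduction

How large can the Betti numbers of an $n$-vertex complex be if its links are highly connected? Let $X$ be a $k$-complex with complete $(k-1)$-skeleton, and suppose that $\tilde H_{k-2}$ of every vertex link vanishes over a field $\mathbb F$. Abu-Fraiha and Meshulam [AM] proved that
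$$(k+1)\,\tilde\beta_{k-1}(X)\le\binom{n-2}{k},\tag{1}$$
with equality exactly when every vertex link is $\mathbb F$-acyclic (a *hypertree*). They attained equality for $k\le3$ and infinitely many $n$. They conjectured that for large $n$ integrality is the only obstruction.

The classical bounds of this kind concern manifolds. Heawood's bound for surfaces is sharp with three exceptions, by Ringel [Ri] and Jungerman–Ringel [JR]. For a triangulated closed connected $d$-manifold $M$ with $d\ge3$, a theorem of Novik and Swartz [NS] gives (see [LSS])
$$\binom{d+2}{2}\beta_1(M;\mathbb F_2)\le\binom{n-d-1}{2}.\tag{2}$$

Write $\mathsf S=S^{d-1}\times S^1$, let $\tilde{\mathsf S}$ be the non-orientable $S^{d-1}$-bundle over $S^1$, and write $bW$ for the connected sum of $b$ copies of $W$. A connected complex $M$ is *$\mathbb F$-tight* if $H_*(M[S];\mathbb F)\to H_*(M;\mathbb F)$ is injective for every induced subcomplex $M[S]$. We settle three problems.

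1. Is (2) sharp for all but finitely many $b\mathsf S$ and $b\tilde{\mathsf S}$ in each dimension [LSS, Question 6]?
2. Are there infinitely many tight triangulated closed manifolds in any fixed dimension $d\ge3$ (see [BDSS])?
3. Does a tight triangulation minimize every face number among the triangulations of its manifold? This is the Kühnel–Lutz conjecture [KL].

**Previous results.** For the first two problems, only finitely many examples were known in each dimension. They include Kühnel's with $b=1$ [Kü], Bagchi and Datta's with $(d,b)=(4,3)$ [BD], and Datta and Singh's with $n=d^2+5d+5$ [DS]. Computer searches gave further examples in dimensions 3, 4 and 5 [LSS, BDSS], including tight 3-manifolds with up to 109 vertices. The Kühnel–Lutz conjecture holds for $d\le3$, by Bagchi, Datta and Spreer [BDS].

### New results

Fix $d\ge3$ and put
$$D=d+1,\qquad h=\binom{d+2}{2}.$$

**Theorem A.** For all large $b$, the minimum number of vertices in a triangulation of $b\mathsf S$, and also of $b\tilde{\mathsf S}$, is
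$$\left\lceil\tfrac12\left(2d+3+\sqrt{1+4(d+1)(d+2)b}\right)\right\rceil .$$
More generally, for every closed connected PL $d$-manifold $W$ there is an integer $\kappa(W)\ge0$ with the following property. For all large $b$, the minimum number of vertices in a PL triangulation of $W\#b\mathsf S$ is the least $n>D$ with $\binom{n-D}{2}\ge hb+\kappa(W)$.

**Theorem B.** For all large $n$ such that $b=\binom{n-D}{2}/h$ is an integer, both $b\mathsf S$ and $b\tilde{\mathsf S}$ have tight triangulations with $n$ vertices. The first is tight over every field, and the second over $\mathbb F_2$.

By [BDS], every tight triangulated closed 3-manifold is $b\mathsf S$ or $b\tilde{\mathsf S}$ with $20b=(n-4)(n-5)$. So Theorem B determines, up to finitely many cases, which closed 3-manifolds have tight triangulations.

**Theorem C.** The Kühnel–Lutz conjecture is false, even for the number of vertices. There is $c>0$ such that, for infinitely many $n$, some closed orientable PL 4-manifold has a triangulation with $n$ vertices and another with at least $(1+c)n$ vertices, both tight over every field.

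**Theorem D.** Fix $k\ge1$ and a field. Equality is attained in (1) for all large $n$ such that $k+1$ divides $\binom{n-2}{k}$.

Theorem D is the case $\ell=0$ of the conjecture in [AM], which concerns links of $\ell$-faces. We do not treat $\ell\ge1$.

Theorems A–C follow from one existence theorem. From now on, a *manifold* is a closed connected combinatorial $d$-manifold, and $\cong$ denotes PL homeomorphism. Let $G(M)$ be the graph of $M$. If $M$ has $n$ vertices, put
$$g(M)=e(G(M))-Dn+h=\binom{n-D}{2}-\#\{\text{non-edges of }M\}.\tag{3}$$
The Novik–Swartz theorem states that $g(M)\ge h\beta_1(M;\mathbb F_2)$. Call $M$ *$\mathbb F$-pretight* if $H_i(M[S];\mathbb F)\to H_i(M;\mathbb F)$ is injective for all $S$ and all $1\le i\le d-2$.

**Theorem E.** Let $\mathcal K$ be a finite family of manifolds, the orientable ones being oriented. There is $\varepsilon>0$ such that the following holds for large $n$. Let $G$ be an $n$-vertex graph with minimum degree $\delta(G)\ge(1-\varepsilon)n$. Let $K_1,\dots,K_s\in\mathcal K$, with repetitions allowed and $0\le s\le\varepsilon n^2$. Suppose that
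$$b=\frac1h\Big(e(G)-Dn+h-\sum_i g(K_i)\Big)$$
is an integer. Then $G$ is the graph of a manifold
$$M\cong K_1\#\cdots\#K_s\#b\mathsf S .$$
If $G$ is complete and every $K_i$ is $\mathbb F$-orientable and $\mathbb F$-pretight, then $M$ is $\mathbb F$-tight.

**Method.** We add handles, as in Walkup [Wk], while keeping the vertex set fixed. Most of $G$ is decomposed into copies of the graph of one manifold $J$. These copies are connected using edges from a random reservoir, and an absorber uses up the rest of the reservoir. Since $J$ has large minimum degree, few connections are needed. Since it has bounded chromatic number, the decomposition tolerates the removal of the absorber.

The absorption strategy comes from design theory [Ke, BKLO]. We borrow the idea of switchers from [GKLMO], and that of a sparse absorber for all subgraphs of a reservoir from [DP]. The main external input is the following consequence of [GKLMO, Corollary 1.6(i)].

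**Decomposition theorem.** For every $r$ there is $c_r>0$ with the following property. Let $H$ be a connected $r$-colourable graph whose degrees have greatest common divisor 1. Every graph $G$ on $n\ge n_0(H)$ vertices with $\delta(G)\ge(1-c_r)n$ and $e(H)\mid e(G)$ is an edge-disjoint union of copies of $H$.

Sections 2–5 prove Theorem E, and Section 6 deduces Theorems A–C. Section 7 proves Theorem D independently. We identify graphs with their edge sets, and write $F-u+v$ for $(F\setminus\{u\})\cup\{v\}$.

## 2. Gluing

Suppose that the intersection of manifolds $M$ and $K$ consists of $t\ge1$ pairwise disjoint common facets and their faces. Deleting these $t$ facets from $M\cup K$ gives the *gluing* $M\oplus K$. The link of a common vertex is the connected sum of its two links, so $M\oplus K$ is a manifold. Its graph is $G(M)\cup G(K)$. Since $D^2-\binom D2=h$,
$$g(M\oplus K)=g(M)+g(K)+(t-1)h.\tag{4}$$

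Topologically, $M\oplus K$ is a connected sum of $M$, $K$ and $t-1$ manifolds, each equal to $\mathsf S$ or $\tilde{\mathsf S}$. The gluing is *coherent* if $M$ and $K$ are oriented and give opposite orientations to every common facet. It then inherits both orientations, and
$$M\oplus K\cong M\#K\#(t-1)\mathsf S.\tag{5}$$
Formula (5) also holds if $M$ or $K$ is non-orientable, because $W\#\tilde{\mathsf S}\cong W\#\mathsf S$ for non-orientable $W$.

A *stacked sphere* is obtained from boundaries of $D$-simplices by gluings with $t=1$. It has $g=0$.

**Lemma 1.** (a) A gluing of $\mathbb F$-pretight manifolds is $\mathbb F$-pretight. In particular, stacked spheres are pretight over every field.

(b) An $\mathbb F$-orientable, $\mathbb F$-pretight manifold with complete graph is $\mathbb F$-tight.

*Proof.* (a) The complexes $U=M\cup K$ and $M\oplus K$ have the same $(d-1)$-skeleton, so it suffices to treat $U$. Put $I=M\cap K$. This is a disjoint union of simplices. Hence, for $i\ge1$, we have $H_i(I[S])=0$, and $H_{i-1}(I[S])\to H_{i-1}(I)$ is injective. Map the Mayer–Vietoris sequence
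$$0\to H_i(M[S])\oplus H_i(K[S])\to H_i(U[S])\to H_{i-1}(I[S])$$
to the same sequence for the whole vertex set. For $1\le i\le d-2$ both outer maps are injective, so the middle one is too. Simplex boundaries are clearly pretight.

(b) Let $V$ be the vertex set and $\emptyset\ne S\ne V$. Degree 0 is clear, and $H_d(M[S])=0$. Lefschetz duality gives
$$H_j(M,M[S])\cong H^{d-j}(M[V\setminus S]).\tag{6}$$
Thus $H_d(M,M[S])\cong\mathbb F$, and the injection $H_d(M)\to H_d(M,M[S])$ is onto. By exactness, $H_{d-1}(M[S])\to H_{d-1}(M)$ is injective. ∎

### Pieces

A *piece* is a manifold $K$ together with a partition of its vertex set into facets, called *ports*. If $K$ is oriented, each port is given the orientation opposite to its orientation in $K$. If $K$ is non-orientable, the ports are oriented arbitrarily. Edges joining different ports are *cross edges*. By (3), a piece with $t$ ports has
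$$g(K)+(t-1)h\tag{7}$$
cross edges.

Suppose that the ports of $K$ are facets of $M$, and that no cross edge is an edge of $M$. A common face contains no cross edge, so it lies in a port. We can therefore form $M\oplus K$, which we call *attaching* $K$. This removes the ports, keeps the other facets and the vertex set of $M$, and adds exactly the cross edges to the graph. If $M$ and $K$ are oriented and the ports are positively oriented in $M$, the gluing is coherent.

Every manifold $K$ can be made into a piece $K^+$ by stellar subdivisions of facets, which are gluings with simplex boundaries. For each original vertex $v$ in turn, take a facet containing $v$. Subdivide $D-1$ times, each time passing to a new facet in which one of the starting facet's other vertices has been replaced. The last facet consists of $v$ and the $D-1$ new vertices, and is a port. We have $K^+\cong K$ and $g(K^+)=g(K)$, and pretightness is preserved.

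### Tubes

For disjoint ordered $D$-sets $x=(x_1,\dots,x_D)$ and $y=(y_1,\dots,y_D)$, put
$$\sigma_i=\{x_1,\dots,x_i,\ y_1,\dots,y_{D+1-i}\}\qquad(1\le i\le D).$$
These simplices form the staircase triangulation of a prism. Its boundary is a stacked sphere $T(x,y)$, whose facets are the $D$-subsets of the $\sigma_i$ other than the sets $\sigma_i\cap\sigma_{i+1}$. We call $T(x,y)$ a *tube*. It is a piece with ports $x,y$ and with the $h$ cross edges
$$E(x,y)=\{x_iy_j:i+j\le D+1\}.$$

Given orientations of the two sets, call the pair of orderings $(x,y)$ *admissible* if some orientation of $T(x,y)$ gives its ports these orientations. Unless stated otherwise, tubes are attached using admissible orderings. We use two facts.

**(T1)** Transposing two entries of $x$, or two entries of $y$, interchanges admissible and inadmissible pairs. As $D\ge4$, we may prescribe $x$, $y_1$ and $y_2$ and still make the pair admissible.

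**(T2)** Attaching $T(x,y)$ creates the facets $x-x_i+y_1$ and $y-y_i+x_1$ for all $i<D$. The orientation of $x-x_i+y_1$ is obtained from that of the removed facet $x$ by substituting $y_1$ for $x_i$.

The orientation rule is that of a stellar subdivision of $x$, since these facets lie in the boundary of $\sigma_D=x+y_1$.

## 3. Creating prescribed facets

Let $V$ be a set of $n$ vertices. A *matching* is a family of disjoint $D$-sets. A *kit* in a manifold on $V$ consists of the following facets, all distinct:

- a *home* $F_v\ni v$ for each $v\in V$, with every vertex lying in at most $4D$ homes;
- the members of a list of matchings.

**Lemma 2.** Let $\alpha>0$ be small in terms of $D$, let $n$ be large, and let $G$ be a graph on $V$ with $\delta(G)\ge(1-\alpha)n$. By attaching tubes to a stacked sphere on $V$, one can obtain an oriented manifold $M_0$ such that:

- $G(M_0)$ is a subgraph of $G$ with maximum degree at most $3D\alpha n$;
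- $M_0$ has two kits with no common facet, each containing $\lceil\alpha n\rceil$ matchings of size $m=\lfloor n/(3D)\rfloor$.

*Proof.* Start with the boundary of the union of the simplices $\{i,\dots,i+D\}$, $1\le i\le n-D$. This is a stacked sphere of maximum degree $2D$. By the Sauer–Spencer theorem [SS], two $n$-vertex graphs whose maximum degrees satisfy $2\Delta_1\Delta_2<n$ can be placed edge-disjointly. So we can label $V$ so that the graph of this sphere lies in $G$.

The sets $F(i,j)=\{i,\dots,i+D\}\setminus\{i+j\}$, for $j=1,2,3$, are distinct facets. Each vertex lies in at most $3(D+1)\le4D$ of them. Take the two homes of $v$ to be:

- $F(v,1)$ and $F(v,2)$, if $v\le D$;
- $F(v-D,3)$ and $F(v,3)$, if $D<v\le2D$;
- $F(v-D,1)$ and $F(v-D,2)$, if $v>2D$.

Choose $2m$ disjoint facets $F(i,3)$ with $i>2D$ and call them *active*. Perform $2\lceil\alpha n\rceil$ rounds, as follows.

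Call two active facets compatible if all pairs between them are edges of $G$ not yet in the manifold. Each is incompatible with at most $D(\alpha n+3D\alpha n)<m-1$ others. By Dirac's theorem, the active facets split into $m$ compatible pairs. Attach a tube $T(x,y)$ to each pair. The facets $x-x_1+y_1$ and $y-y_1+x_1$ become the new active facets. The $m$ facets $x-x_2+y_1$ form a matching, which we set aside for a kit.

A round raises each degree by at most $D$, so the degree bound holds throughout. Only active facets are ever removed. ∎

Put $R=2D^2$. A graph $X$ on $V$ is *$\gamma$-rich* for a matching if, for every set $S$ of at most $R$ vertices, at least $\gamma n$ members of the matching lie in the common $X$-neighbourhood of $S$. Such members are disjoint from $S$.

**Lemma 3.** For every $\gamma>0$ there is $\eta>0$ such that the following holds for large $n$. Let $M$ be an oriented manifold on $V$ with a kit containing at least $\gamma n$ matchings, and let $X$ be $\gamma$-rich for each of them. Let $\mathcal P$ be a family of oriented $D$-sets, with every vertex in at most $\eta n$ members. Assume that $G(M)$, $X$ and the cliques on the members of $\mathcal P$ are pairwise edge-disjoint.

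Then, by attaching tubes, we can make all members of $\mathcal P$ positively oriented facets. All facets of $M$ outside the kit survive. The added edges are exactly the clique edges and a subgraph of $X$ with maximum degree at most $\gamma n/(4R)$.

*Proof.* Split $\mathcal P$ into $N\le6D\eta n/\gamma+1$ batches of size at most $\gamma n/(4D+4)$. For small $\eta$, we can give each batch its own matching from the kit. We treat the members of $\mathcal P$ one at a time, updating the homes as we go.

Let $P=(v_1,\dots,v_D)$ be the next member, positively ordered. Successively choose unused members $B_0,\dots,B_D$ of its matching. We require each $B_i$ to be completely joined, by unused edges of $X$, to
$$F_{v_1}\cup\dots\cup F_{v_D}\cup B_0\cup\dots\cup B_{i-1}.$$
This set has at most $R$ vertices, so richness gives $\gamma n$ candidates. At most $\gamma n/4$ have been used. While the claimed degree bound holds, at most $\gamma n/4$ are excluded by used edges. So the choice is possible.

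*First stage.* For $i=1,\dots,D$, attach a tube with $x$ an ordering of $B_i$, $y$ an ordering of $F_{v_i}$, and $y_1=v_i$. Make $B_i-x_1+v_i$ the new home of $v_i$, and put $B_i'=B_i-x_2+v_i$.

*Second stage.* Write $B_0=(z_1,\dots,z_D)$, positively ordered, and put
$$Q_i=(v_1,\dots,v_i,z_{i+1},\dots,z_D).$$
For $i=1,\dots,D$, attach a tube with $x$ an ordering of $Q_{i-1}$, $y$ an ordering of $B_i'$, $x_1=z_i$ and $y_1=v_i$. By (T2), this makes $Q_i$ a positively oriented facet. At the end we have $Q_D=P$.

We check that all cross edges are new. This is clear in the first stage. In the second stage, the $i$th tube adds the clique edges $v_jv_i$ with $j<i$. Its other cross edges lie in $X$, and they either meet $B_0$ or join some $v_j$, $j<i$, to $B_i$. The first stage did not involve $B_0$. It also did not join $v_j$ to $B_i$: the old home of $v_i$ did not contain $v_j$, since $v_jv_i$ was not yet an edge. Finally, the earlier second-stage tubes for $P$ are disjoint from $B_i'$.

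It remains to verify the degree bound. A vertex $w$ gains at most $3D^2$ edges while one member is treated. It gains edges only if it lies in a chosen $B_i$ or in a home that is removed. The first event occurs at most $N$ times. A removed home containing $w$ is of one of three kinds:

- a home of $w$ itself, which happens at most $\eta n$ times;
- an original home, which happens at most $4D$ times;
- a home made from a chosen $B_i\ni w$, which happens at most $N$ times.

So $w$ gains at most $3D^2(2N+\eta n+4D)$ edges. This is at most $\gamma n/(4R)$ when $\eta$ is small and $n$ is large. ∎

## 4. The absorber and the piece $J$

A *template* is a graph $A$ together with a family of oriented $D$-sets, again called ports, such that $A$ and the cliques on the ports are pairwise edge-disjoint. The union of these graphs is the *support* of the template.

An edge set is *tiled* over the ports if it is a disjoint union of sets $E(x,y)$, where each $(x,y)$ is an admissible ordering of two disjoint ports and no port is used twice. The size of a tiled set is divisible by $h$.

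**Lemma 4.** For two vertex-disjoint edges $e,e'$ there is a template $\Sigma$ such that both $\Sigma+e$ and $\Sigma+e'$ are tiled. The four ends of $e,e'$ form an independent set in its support.

*Proof.* Take a path $w_0w_1\dots w_{11}$ with $e=w_0w_1$ and $e'=w_{10}w_{11}$. Take a disjoint cycle with consecutive vertices $u_l$, $l\in\mathbb Z_{10}$. For $i=1,\dots,10$, define
$$x^i=(w_{i-1},w_{i+1},*,\dots,*,u_{3i}),\qquad y^i=(u_{3i-1},u_{3i+1},*,\dots,*,w_i),$$
where every star is a new vertex. These twenty sets are the ports, oriented so that each $(x^i,y^i)$ is admissible. We have
$$E(x^i,y^i)=E_i\cup\{w_{i-1}w_i,\ u_{3i-1}u_{3i}\},$$
where $E_i=\{x^i_ay^i_b: a,b<D,\ a+b\le D+1\}$.

Transpose the first two entries of both $x^i$ and $y^i$. The pair stays admissible and $E_i$ is unchanged. The other two edges become $w_iw_{i+1}$ and $u_{3i}u_{3i+1}$.

Let $\Sigma$ consist of all the $E_i$, the cycle, and the path $w_1\dots w_{10}$. Since $3i$ runs through $\mathbb Z_{10}$, the original orderings tile $\Sigma+e$ and the transposed ones tile $\Sigma+e'$.

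We must check that the path, the cycle, the $E_i$ and the twenty cliques are edge-disjoint. A pair containing a star belongs to only one index $i$, and so occurs at most once. Besides the path and cycle edges, the only pairs of type $ww$ or $uu$ are the distinct pairs $w_{i-1}w_{i+1}$ and $u_{3i-1}u_{3i+1}$. For a pair $w_ju_l$, the residue $l-3j$ modulo 10 is:

- $\pm3$, for the two pairs in $x^i$;
- $\pm1$, for the two pairs in $y^i$;
- $\pm2$ or $\pm4$, for the four pairs in $E_i$.

These eight residues are distinct, and the residue together with $j$ determines $i$. So no pair is repeated. The list of $ww$ pairs also shows that $\{w_0,w_1,w_{10},w_{11}\}$ is independent in the support. ∎

**Lemma 5.** For every set $Z$ of $h$ edges there is a template $A_Z$ such that both $A_Z$ and $A_Z\cup Z$ are tiled. Its number of vertices is bounded in terms of $D$, and $V(Z)$ is independent in its support.

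*Proof.* Write $Z=\{e_1,\dots,e_h\}$. Take an oriented tube on new vertices, with cross edges $t_1,\dots,t_h$. For each $j$, take the template $\Sigma_j$ of Lemma 4 for $e_j,t_j$, with all its other vertices new. Put $A_Z=\bigcup_j(\Sigma_j+t_j)$. Its ports are those of the tube and of all the $\Sigma_j$. Then $A_Z$ is tiled, and so is
$$A_Z\cup Z=\{t_1,\dots,t_h\}\cup\bigcup_j(\Sigma_j+e_j).\qquad∎$$

We place templates by a standard greedy argument.

**Lemma 6.** Fix $C\geq 1$ and $0<\theta\le1/(30C^3)$. Let $n$ be large and let $\Gamma$ be a graph on $V$ with $\delta(\Gamma)\ge(1-1/(4C))n$. Consider at most $\theta n^2$ graphs, each with at most $C$ vertices and with an independent, possibly empty, set of roots in $V$. Suppose that each vertex of $V$ is a root of at most $\theta n$ of them. Then the graphs can be embedded edge-disjointly in $\Gamma$, fixing the roots, so that their union has maximum degree at most $6C^2\theta n$.

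*Proof.* Embed the graphs in turn, one vertex at a time. Never choose a vertex that has already served as a non-root at least $4C\theta n$ times. This excludes at most $n/4$ vertices. It also ensures that each vertex lies in at most $6C\theta n$ copies, which gives the degree bound.

Require each new image to be joined by unused edges of $\Gamma$ to all vertices already placed in its copy, including the roots. This excludes at most $n/4+6C^3\theta n<n/2$ further vertices. So a choice always remains. ∎

**Lemma 7.** For every $L\ge1$ there is an oriented piece $J$, built from stacked spheres by coherent gluings, whose graph is $2D$-colourable, has minimum degree at least $L$, and has degrees with greatest common divisor 1.

*Proof.* We maintain a proper colouring by $\{1,\dots,D\}\times\mathbb Z_2$ in which each port has exactly one vertex with each first coordinate. Start with a tube, colouring $x_i$ by $(i,0)$ and $y_i$ by $(i,1)$.

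Given such a piece, take a disjoint copy and flip the second coordinate of its colours. Let $F=\{v_1,\dots,v_D\}$ be a port, indexed by first coordinate, and let $F'=\{v_1',\dots,v_D'\}$ be its copy. Join them by an admissible tube with $x=(v_1,\dots,v_D)$, $y_1=v_1'$ and $y_2=v_3'$. Do this for every port. The first tube connects the two copies by two gluings with $t=1$, and the others are attached as usual.

The colouring remains proper because $F$ and $F'$ use disjoint sets of colours. Take the facets $F-v_1+v_1'$ and $F'-v_1'+v_1$ as the new ports. Every degree has increased. The vertex $v_3$ gains $D-2$ edges and $v_3'$ gains $D-1$, so their degrees differ by one. Repeating the construction $L$ times gives $J$. ∎

## 5. Proof of Theorem E

Let $C$ bound the numbers of vertices of the templates $A_Z$ and of the pieces $K^+$, $K\in\mathcal K$. Choose constants in this order:

1. $\alpha$, small in terms of $C$, $D$ and $c_{2D}$;
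2. $\varepsilon$, small in terms of $\alpha$, $C$ and $D$;
3. $\gamma=\varepsilon^{RD}/(16D)$;
4. $L$, so large that Lemma 3 holds for $\gamma$ with $\eta=1/L$.

Take $J$ from Lemma 7, and let $n$ be large.

**Step 1: the initial manifold.** Take $M_0$ and its two kits from Lemma 2. The graph $G_0=G-G(M_0)$ has minimum degree at least $(1-4D\alpha)n$.

Every graph on $V$ with minimum degree at least $(1-5D\alpha)n$ is $1/(4D)$-rich for every matching in the kits. Indeed, a set of at most $R$ vertices excludes at most $5DR\alpha n$ of the $m$ members.

**Step 2: the reservoir.** Independently place each edge of $G_0$ in $X$ with probability $\varepsilon$, in $Y$ with probability $2\varepsilon$, and otherwise in neither.

Fix a matching of the second kit and a set $S$ with $|S|\le R$. At least $n/(4D)$ members are completely joined to $S$ in $G_0$. Each is completely joined to $S$ in $X$ with probability at least $\varepsilon^{RD}$, independently of the others. By Chernoff's inequality and a union bound, we can fix an outcome in which:

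- $X$ is $2\gamma$-rich for every matching of the second kit;
- $X\cup Y$ has maximum degree at most $4\varepsilon n$;
- $|Y|\ge|X|$.

Shrink $Y$ so that $|Y|=|X|$. List the edges of $X\cup Y$, alternating between $X$ and $Y$. Let $\mathcal Z$ be the family of all $h$-sets contained in some $2h$ consecutive terms. Each edge lies in at most $2^{4h}$ members of $\mathcal Z$. This family has the following property.

**(∗)** If $X^*\subseteq X$ and $h$ divides $|X^*|+|Y|$, then $X^*\cup Y$ is a disjoint union of members of $\mathcal Z$.

To see this, cut the subsequence $X^*\cup Y$ into consecutive groups of $h$. Successive terms of the subsequence are at distance at most two in the list, so every group belongs to $\mathcal Z$.

**Step 3: installing the absorber.** Apply Lemma 6 in $G_0-X-Y$, with $\theta=2^{4h+2}\varepsilon$. Embed the support of $A_Z$, rooted at $V(Z)$, for every $Z\in\mathcal Z$. Also embed the graphs of $K_1^+,\dots,K_s^+$, without roots. Identify these templates and pieces with their images.

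Let $U$ be the union of all the embedded graphs, let $A=\bigcup_ZA_Z$, and let $\mathcal P_1$ be the family of all their ports. Every vertex has degree at most $6C^2\theta n$ in $U$, and so lies in at most that many ports.

The graph $G_1=G_0-X-Y-U$ has minimum degree at least $(1-5D\alpha)n$. It is therefore $\alpha$-rich for the matchings of the first kit. Apply Lemma 3 with parameter $\alpha$, the first kit, the graph $G_1$ and the family $\mathcal P_1$. This is allowed because $\varepsilon$ is small in terms of $\alpha$.

We obtain a manifold $M_1$ in which all members of $\mathcal P_1$ are positively oriented facets and the second kit survives. The unused part $G_2$ of $G_1$ has minimum degree at least $(1-6D\alpha)n\ge(1-c_{2D})n$.

**Step 4: decomposing the rest.** Move fewer than $e(G(J))$ edges from $X$ to $G_2$, so that its size becomes divisible by $e(G(J))$. The remaining graph $X'\subseteq X$ is still $\gamma$-rich for the matchings of the second kit.

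By the decomposition theorem, the enlarged $G_2$ is an edge-disjoint union of copies of $G(J)$. Regard each as a copy of the piece $J$, and let $\mathcal P_2$ be the family of their ports. Each vertex lies in at most $n/L$ copies, and hence in at most $n/L$ members of $\mathcal P_2$.

Apply Lemma 3 to $M_1$ with parameter $\gamma$, the second kit, the graph $X'$ and the family $\mathcal P_2$. We obtain a manifold $M_2$ in which all members of $\mathcal P_1\cup\mathcal P_2$ are positively oriented facets. Let $X^*$ be the unused part of $X'$.

**Step 5: absorption.** The edges of $G$ outside $M_2$ are partitioned into $A$, $X^*$, $Y$, the cross edges of the copies of $J$, and the cross edges of the $K_i^+$.

Work modulo $h$. By (4), $g(M_2)\equiv g(J)\equiv0$, so $e(G(M_2))\equiv Dn$. Also $|A|\equiv0$, because $A$ is tiled. Using (7), we get
$$|X^*|+|Y|\equiv e(G)-Dn-\sum_ig(K_i)\equiv0 .$$
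By (∗), the set $X^*\cup Y$ is partitioned by a subfamily of $\mathcal Z$. Use the tiling of $A_Z\cup Z$ for each $Z$ in this subfamily, and the tiling of $A_Z$ for every other $Z$. This tiles $A\cup X^*\cup Y$.

Attach to $M_2$ the tubes of this tiling, the copies of $J$, and the oriented $K_i^+$. These gluings are coherent. Then attach the non-orientable $K_i^+$. All these attachments are possible, because the pieces have distinct ports and pairwise disjoint sets of new cross edges.

The resulting manifold $M$ has graph $G$. By (4) and (5), there is $b'\geq 0$ such that
$$M\cong K_1\#\cdots\#K_s\#b'\mathsf S\qquad\text{and}\qquad g(M)=\sum_ig(K_i)+hb'.$$
Hence $b'=b$. Finally, $M$ was built by gluings from the $K_i$ and stacked spheres, so Lemma 1 gives the assertion about tightness. ∎

## 6. Proofs of Theorems A, B and C

Take a stacked sphere with two disjoint facets not joined by any edge, and attach a tube with an inadmissible ordering. This gives a manifold $\tilde K\cong\tilde{\mathsf S}$ that is pretight and has $g(\tilde K)=h$. Recall that $\tilde{\mathsf S}\#(b-1)\mathsf S\cong b\tilde{\mathsf S}$.

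**Proof of Theorem A.** Define
$$\kappa(W)=\min\{g(K)-ha:\ a\ge0,\ K\cong W\#a\mathsf S\}.$$
By the Novik–Swartz theorem, these integers are at least $h\beta_1(W;\mathbb F_2)\ge0$. So the minimum is attained, say by $(K,a)$. By (3), every $n$-vertex PL triangulation of $W\#b\mathsf S$ satisfies $\binom{n-D}{2}\ge hb+\kappa(W)$.

For large $b$, take the least such $n>D$. Then $r=\binom{n-D}{2}-hb-\kappa(W)$ satisfies $0\le r<n$. Let $G$ be the complete graph on $n$ vertices minus a path with $r$ edges. Theorem E, with the single summand $K$, gives an $n$-vertex triangulation of
$$K\#(b-a)\mathsf S\cong W\#b\mathsf S.$$

The simplex boundary and $\tilde K$ show that $\kappa(S^d)=0$ and $\kappa(\tilde{\mathsf S})=h$. This yields the displayed formula for $b\mathsf S$ and $b\tilde{\mathsf S}$. For these manifolds, the lower bound (2) also covers triangulations that are not PL. ∎

**Proof of Theorem B.** Apply Theorem E to the complete graph, first with no summand and then with the single summand $\tilde K$. ∎

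**Proof of Theorem C.** Here $D=5$ and $h=15$. We use the 9-vertex complex projective plane $P$ [KB] and the 16-vertex combinatorial manifold $Q$ homeomorphic to the K3 surface [CK]. Orient them to have signatures $1$ and $-16$. Let $\bar P$ denote $P$ with the opposite orientation.

Both $P$ and $Q$ have complete 2-skeleton. Therefore
$$g(P)=\binom42=6,\qquad g(Q)=\binom{11}2=55.$$
They are also pretight over every field. Indeed, their induced subcomplexes have $H_1=H^1=0$. By (6), the relative groups $H_3$ then vanish, which gives injectivity in degree 2.

The simply connected manifolds $Q\#P$ and $4P\#19\bar P$ have odd indefinite intersection forms of the same rank and signature. Their forms are therefore isomorphic. PL 4-manifolds are smoothable. By Wall's theorem [Wl], closed simply connected smooth 4-manifolds with isomorphic forms become diffeomorphic after connected sum with sufficiently many copies of $S^2\times S^2$. Also $P\#(S^2\times S^2)\cong2P\#\bar P$. So, for some $j\geq 0$, the simplicial connected sums
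$$K=Q\#(j+1)P\#j\bar P,\qquad K'=(j+4)P\#(j+19)\bar P$$
are PL homeomorphic as oriented manifolds. Both are pretight by Lemma 1. By (4),
$$g(K)=61+12j,\qquad g(K')=138+12j=g(K)+77.$$

Take $\varepsilon<1$ from Theorem E for $\mathcal K=\{K,K'\}$. Let $m,m'$ be large multiples of $2310=2\cdot15\cdot77$ with $(1+\varepsilon/2)m\le m'\le(1+\varepsilon)m$. Put
$$s=\frac{\binom{m'}2-\binom m2}{77},\qquad b=\frac{\binom m2-s\,g(K)}{15}=\frac{\binom{m'}2-s\,g(K')}{15}.$$
Then $s$ is a multiple of 15, $b$ is an integer, and $s\le\varepsilon m^2$.

Apply Theorem E to the complete graph on $m+5$ vertices with $s$ copies of $K$. Apply it again to the complete graph on $m'+5$ vertices with $s$ copies of $K'$. We obtain two triangulations of the PL manifold $sK\#b\mathsf S$, both tight over every field. The theorem follows with $c=\varepsilon/3$. ∎

## 7. Hypertree links: proof of Theorem D

For $k=1$, take a perfect matching. Let $k\ge2$ and $|V|=n$. By hypothesis,
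$$t=\frac n{k+1}\binom{n-2}{k-1}=\binom{n-1}k-\frac1{k+1}\binom{n-2}k$$
is an integer. Call a family of $k$-sets *independent* if their boundaries are linearly independent over $\mathbb F$.

### Reduction

We shall colour exactly $t$ of the $k$-subsets of $V$ red, and the rest blue. Let $N_v$ be the family of $(k-1)$-sets $f\not\ni v$ such that $f+v$ is blue. A red set is *$v$-eligible* if all its $(k-1)$-subsets lie in $N_v$.

It suffices to partition the red sets into independent families $T_v$, $v\in V$, with $T_v$ consisting of $v$-eligible sets. To see this, add the simplices $\rho+v$, $\rho\in T_v$, to the complete $(k-1)$-skeleton. Each has exactly one red $k$-subset. So there are $t$ distinct simplices, and each red set lies in exactly one of them.

The top faces of the link of $u$ are the members of $T_u$ and the sets $\rho-u+v$ with $u\in\rho\in T_v$. Each set of the second kind has the free face $\rho-u$. Hence the link has no top-dimensional cycle, and so has at most $\binom{n-2}{k-1}$ top faces. The total over all links is $(k+1)t=n\binom{n-2}{k-1}$. So every link attains this maximum and is a hypertree.

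### A random structure

Make the following choices independently.

- Colour each $k$-set red with probability $\pi=t/\binom nk=k/(k+1)-o(1)$.
- *Mark* each $k$-set with probability $1/\log n$.
- For each $v$, form $W_v\subseteq V-v$ by including each vertex with probability $n^{-2/3}$.

Then independently *reserve* each marked set $\rho$ for a uniformly random vertex $v$ with $|\rho\cap W_v|\ge2$, if there is one.

Let $N_v^0$ consist of the members of $N_v$ that meet $W_v$. For a $(k-1)$-set $f$, define
$$A_f=\{v:f\in N_v\setminus N_v^0\},\qquad R_f=\{w\notin f:f+w\text{ is red}\},$$
and let $U_f$ consist of those $w\in R_f$ with $f+w$ unmarked. Let $\Gamma_f$ be the bipartite graph joining $v\in A_f$ to $w\in R_f$ when $w\in W_v$ and $f+w$ is $v$-eligible.

With probability $1-n^{-\omega(1)}$, the following hold for all $f,f'$ and $v$.

**(P1)** We have $|A_f|\sim n/(k+1)$, $|U_f|\sim|R_f|\sim kn/(k+1)$ and $|U_f\cap U_{f'}|\ge n/3$.

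**(P2)** In $\Gamma_f$, any $j\le n^{0.9}$ vertices of $A_f$ have at least $2kj$ neighbours in $U_f$, and any $j\le n^{0.9}$ vertices of $R_f$ have at least $j$ neighbours. Any two sets of size greater than $n^{0.9}$ on opposite sides are joined by an edge.

**(P3)** Let $L_v$ be the complex consisting of all subsets of $V-v$ of size at most $k-2$, the members of $N_v^0$, and those red sets reserved for $v$ whose $(k-1)$-subsets all lie in $N_v^0$. Then $\tilde H_i(L_v)=0$ for $i\le k-2$.

Property (P1) follows from Chernoff's inequality.

For (P2), condition on the colours and marks of the $k$-sets containing $f$, and on all the sets $W_v\cap f$. This determines $A_f,R_f,U_f$. The edge $vw$ is present exactly when $w\in W_v$ and $f-u+v+w$ is blue for every $u\in f$. These events are independent, each with probability $n^{-2/3}(1-\pi)^{k-1}$. Given the sizes in (P1), the failure probability is at most
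$$2\sum_{j\ge1}n^{(2k+1)j}e^{-\Omega(jn^{1/3})}+4^ne^{-\Omega(n^{17/15})}=n^{-\omega(1)}.$$

For (P3) we use Barmak's theorem [Ba]: a complex is $k$-connected if every subcomplex with at most $6^k$ vertices lies in the closed star of a vertex.

With probability $1-n^{-\omega(1)}$, every $W_v$ has at least $n^{1/3}/2$ elements, and every pair lies in at most $\log n$ of the sets $W_v$. Fix such sets. For $S\subseteq V-v$ with $|S|\le6^k$ and for $w\in W_v\setminus S$, consider the event that:

- $\tau+w+v$ is blue for every $(k-2)$-set $\tau\subseteq S$; and
- $f+w$ is red and reserved for $v$, for every $(k-1)$-set $f\subseteq S$ meeting $W_v$.

For distinct $w$ these events are independent, and each has probability at least $(\log n)^{-O(1)}$. So, with probability $1-n^{-\omega(1)}$, a suitable $w$ exists for every $v$ and $S$.

Enlarge $L_v$ by adding every set of size greater than $k$ whose $k$-subsets are all faces. In the enlarged complex, the subcomplex induced on $S$ lies in the star of $w$. By Barmak's theorem it is $k$-connected. Its $(k-1)$-skeleton is $L_v$, which proves (P3).

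The number of red sets is binomial with integer mean $t$, so it equals $t$ with probability at least $n^{-k}$. We can therefore fix an outcome with exactly $t$ red sets that satisfies (P1)–(P3).

### Partitioning the red sets

By (P3), the top boundary map of $L_v$ has rank $|N_v^0|-\binom{n-2}{k-2}$. Choose an independent family $B_v$ of that many $k$-sets of $L_v$. The families $B_v$ are disjoint and consist of marked sets. Let $\mathcal R$ be the family of remaining red sets.

Call $(v,f)$ a *flag* if $v\in A_f$. Since $\sum_v|N_v|=k\big(\binom nk-t\big)$,
$$\#\{\text{flags}\}+\sum_v|B_v|=k\binom nk-kt-n\binom{n-2}{k-2}=t.$$
So there are exactly $|\mathcal R|$ flags. Join the flag $(v,f)$ to $f+w\in\mathcal R$ whenever $vw\in\Gamma_f$.

A perfect matching in this bipartite graph completes the proof. Indeed, let $T_v$ consist of $B_v$ and the sets matched to flags $(v,f)$. A set matched to $(v,f)$ has $f$ as its only $(k-1)$-subset disjoint from $W_v$. Hence no other member of $T_v$ contains $f$, and $T_v$ is independent.

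Since the graph is bipartite, it is enough to find a fractional perfect matching. We first find weights $x(f,\rho)=1/k+o(1)$, for $f\subset\rho\in\mathcal R$, such that
$$\sum_{f\subset\rho}x(f,\rho)=1,\qquad\sum_{\rho\supset f}x(f,\rho)=|A_f|.\tag{8}$$

Start with all weights equal to $1/k$. The excesses $\xi_f$ in the second equation sum to zero, and are uniformly $o(n)$ by (P1). Consider the Johnson graph on the $(k-1)$-sets, in which two sets are adjacent if their union has size $k$. For each unordered pair $f,f'$, send the signed amount $(\xi_f-\xi_{f'})/\binom n{k-1}$ from $f$ to $f'$, divided equally among shortest paths. The net outflow from $f$ is $\xi_f$. The Johnson graph is edge-transitive, has $\Theta(n^k)$ edges and has bounded diameter. So each edge carries $o(1)$.

Reroute the flow on each edge $ff'$ equally through the sets $(f\cap f')+w$ with $w\in U_f\cap U_{f'}$. By (P1), every edge receives $O(n)$ contributions of size $o(1/n)$, so it still carries $o(1)$. The flow now uses only edges $ff'$ with $f\cup f'\in\mathcal R$. For each such edge, transfer its flow from $x(f,f\cup f')$ to $x(f',f\cup f')$. This gives (8).

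Now fix $f$, and put $R_f'=\{w:f+w\in\mathcal R\}\supseteq U_f$. Give each $v\in A_f$ supply 1, and each $w\in R_f'$ demand $x(f,f+w)\in[1/(2k),1]$. Total supply equals total demand. By the max-flow min-cut theorem, the demands can be met along $\Gamma_f$ provided that
$$|A'|+\operatorname{demand}(R')\le|A_f|$$
whenever $A'\subseteq A_f$ and $R'\subseteq R_f'$ have no edge between them.

By (P2), one of these two sets has size at most $n^{0.9}$. If it is $A'$, then at least $2k|A'|$ vertices of $U_f$ lie outside $R'$, and their total demand is at least $|A'|$. If it is $R'$, then at least $|R'|\ge\operatorname{demand}(R')$ vertices of $A_f$ lie outside $A'$. The condition holds in both cases.

By (8), these flows, taken over all $f$, form a fractional perfect matching. ∎
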